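\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\pf}[1]{\noindent{\bf Proof of #1.}\ }
\newcommand{\done}{\par\vskip 5pt\hfill$\Box$\vskip 5pt}
\begin{document}
\title{A Liouville type theorem for fully nonlinear conformally invariant
equations on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Entire solutions of the Yamabe equation on $\R^n$ were classified in the work of
Obata (\cite{O}), Gidas, Ni and Nirenberg (\cite{GNN}), and Caffarelli, Gidas and
Spruck (\cite{CGS}). The $\sigma_k$ equations were studied by Viaclovsky
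(\cite{V}) and by Chang, Gursky and Yang (\cite{CGY}), and general elliptic
conformally invariant equations by Li and Li (\cite{LL}) and by Chu, Li and Li
(\cite{CLL}). The general theorems rest on the method of moving spheres, which is
not available on a manifold without symmetries. On complete noncompact manifolds
with nonnegative Ricci curvature, the subcritical semilinear equation was treated
by Gidas and Spruck (\cite{GS}). The critical one was treated by Fogagnolo,
Malchiodi and Mazzieri (\cite{FMM}), Catino and Monticelli (\cite{CM}), and
Ciraolo, Farina and Polvara (\cite{CFP}), in dimensions at most five or under a
hypothesis at infinity. These restrictions were removed very recently in
\cite{RP}, which also covers the $p$-Laplacian. On closed Einstein manifolds, Wu
(\cite{W}) has extended Obata's theorem to $\sigma_2$.

We prove here a Liouville type theorem for a class of fully nonlinear equations
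on complete manifolds with nonnegative Ricci curvature, in all dimensions and with
no hypothesis at infinity. We know of no earlier fully nonlinear result of this
kind. We also show that, among the $\sigma_k$ equations, such a theorem holds
exactly for $k\le 2$.

Throughout, $(M,g)$ is a smooth, connected, complete Riemannian manifold without
boundary, of dimension $n\ge 3$. To a positive $u\in C^2(M)$ we associate the field
of symmetric endomorphisms
\[
A^u:=v\nabla^2v-\frac12|\nabla v|^2I,\qquad v:=u^{-\frac{2}{n-2}}.
\]
On $\R^n$ this is the operator of \cite{LL}. Whenever $g$ is Ricci-flat, it is the
Schouten tensor of $u^{\frac4{n-2}}g$, with an index raised by that metric. Its
trace is $-\frac2{n-2}u^{-\frac{n+2}{n-2}}\Delta u$. We write $\sigma_k$ for the
$k$-th elementary symmetric function of the eigenvalues,
$H_k:=\sigma_k/\binom nk$, and $\Gamma_k$ for the component of $\{\sigma_k>0\}$
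which contains $I$.

\begin{thm}\label{thm1}
Let $\Ric\ge0$ on $M$, and let $K:(0,\infty)\to(0,\infty)$ be continuous and
nonincreasing. Suppose that a positive function $u\in C^2(M)$ satisfies
\begin{equation}\label{hyp}
H_1(A^u)\ge K(u),\qquad H_2(A^u)\le K(u)H_1(A^u),\qquad\mbox{on } M.
\end{equation}
Then $(M,g)$ is isometric to $\R^n$, and there are $\bar x\in\R^n$ and $a,b>0$ with
\[
u(x)\equiv\Big(\frac{a}{1+b^2|x-\bar x|^2}\Big)^{\frac{n-2}2},\qquad
K(u)\equiv 2b^2a^{-2}.
\]
\end{thm}

\begin{rem}\rm
Let $F$ be any function, defined on a subset $U$ of $\Gamma_1$, such that
\begin{equation}\label{F}
H_2/H_1\le F\le H_1\qquad\mbox{on } U.
\end{equation}
Then Theorem~\ref{thm1} applies to the equation $F(A^u)=K(u)$, $A^u\in U$. Taking
$K\equiv1$ classifies the solutions of the critical equation. Taking
$K(u)=u^{-\beta}$, $\beta>0$, shows that the subcritical equations have no
solution. The basic examples are $H_1$ on $\Gamma_1$, and $H_2^{1/2}$ and $H_2/H_1$
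on $\Gamma_2$.
\end{rem}

\begin{rem}\rm
Let $T:=((\tr A)I-A)/(n-1)$, which corresponds to the Einstein tensor. For every
$1\le k\le n$, the function $F(A)=H_k(T)^{1/k}$ on $\{T\in\Gamma_k\}$ satisfies
(\ref{F}). For $k=n$ this gives an equation of Monge--Amp\`ere type. The upper bound
is Maclaurin's inequality. For the lower bound we may take $H_1(A)=1$ and
$H_2(A)=1-x^2$ with $0<x<1$. The eigenvalues $1+y_i$ of $T$ have $\sum y_i=0$ and
$\sum y_i^2=\frac n{n-1}x^2$, so $|y_i|\le x$. Therefore
\[
y_i-\log(1+y_i)\le\frac{y_i^2}{x^2}\big(-x-\log(1-x)\big)
\le-\frac{y_i^2}{x^2}\log(1-x^2),
\]
and $F\ge(\det T)^{1/n}\ge1-x^2$.
\end{rem}

\begin{rem}\rm
No equation and no ellipticity are assumed in (\ref{hyp}). For instance, $F$ in
(\ref{F}) may depend on the point in an arbitrary way. Theorem~\ref{thm1} is
therefore not contained in \cite{LL} even when $M=\R^n$.
\end{rem}

We do not claim that (\ref{F}) is necessary for every elliptic $F$. The next theorem
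shows that some restriction is unavoidable, in contrast with \cite{LL}.

\begin{thm}\label{thm2}
For $k=3$, let $M^7$ be the bundle of anti-self-dual two-forms on $S^4$ with the
Bryant--Salamon metric. For $k\ge4$, let $M^{2k}$ be $T^*S^k$ with the Stenzel
metric. On each of these complete, Ricci-flat, non-flat manifolds there is a
positive $u\in C^\infty(M)$ with
\[
\sigma_k(A^u)=1,\qquad A^u\in\Gamma_k,\qquad\mbox{on } M.
\]
\end{thm}

\begin{cor}
Let $k\ge1$. The following statement is true if and only if $k\le2$: a complete
Ricci-flat manifold of dimension $n\ge\max\{3,k\}$ which has a conformal metric
with Schouten tensor in $\Gamma_k$ and constant $\sigma_k$ curvature is isometric
to $\R^n$.
\end{cor}

The proof of Theorem~\ref{thm1} starts from a divergence identity of Obata's type.
For constant $K$ it is the identity of lemma 2.1 in \cite{CFP}, and identities of
this kind were used for $\sigma_2$ in \cite{V} and \cite{CGY}. With ordinary cutoff
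functions the error term is not controlled where $u$ is large. This is the source of
the restriction $n\le5$ in \cite{CGY} and \cite{CFP}. Our main step,
Proposition~\ref{prop1}, builds cutoff functions adapted to $u$ by a recursion over
scales. It needs no pointwise upper bound for $u$ or $|\nabla u|$, and no blow-up
analysis.

Until the end of the proof of Theorem~\ref{thm1} we assume its hypotheses, and $C$
denotes positive constants which depend only on $n$. By (\ref{hyp}), $\Delta u<0$,
so $M$ is noncompact. The function $E(t):=K(t^{-\frac{n-2}2})$ is positive and
nondecreasing. We abbreviate $A=A^u$, $H_j=H_j(A)$, $E=E(v)$, and set
\[
w:=\frac12|\nabla v|^2,\qquad N:=A-EI,\qquad G:=v^{-2}|N||\nabla v|,
\]
\[
D:=v^{-n-1}\big[(EH_1-H_2)+w(H_1-E)\big].
\]
Both terms in the bracket are nonnegative. Since $v\nabla^2v=A+wI$,
\begin{equation}\label{lap}
v\Delta v=n(H_1+w)\ge nE+|\nabla v|^2.
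\end{equation}

\begin{lem}\label{lem1}
We have
\begin{equation}\label{G}
G^2\le 2n\,v^{n-2}D\,\Delta v,
\end{equation}
and, for every Lipschitz function $\eta$ with compact support,
\begin{equation}\label{cacc}
\int_M\eta^2D\le C\int_M|\nabla\eta|^2v^{2-n}\Delta v.
\end{equation}
\end{lem}
\pf{Lemma~\ref{lem1}} From $|A|^2=n^2H_1^2-n(n-1)H_2$ we get
\[
|N|^2=n(n-1)(EH_1-H_2)+n(nH_1-E)(H_1-E).
\]
Hence $w|N|^2\le n^2(H_1+w)v^{n+1}D$. By (\ref{lap}), this is (\ref{G}).

Consider the continuous vector field
\[
X:=v^{-n}\big(N-(\tr N)I\big)\nabla v=X_0+(n-1)Ev^{-n}\nabla v,
\]
where $X_0=v^{1-n}(\nabla^2v\,\nabla v-\Delta v\nabla v)+(n-1)v^{-n}w\nabla v$.
For any smooth positive $v$, Bochner's formula gives
\begin{align*}
v^{n+1}\dv X_0&=v^2\big(|\nabla^2v|^2-(\Delta v)^2+\Ric(\nabla v,\nabla v)\big)\\
&\qquad+3(n-1)w\,v\Delta v-2n(n-1)w^2\\
&=n(n-1)(wH_1-H_2)+v^2\Ric(\nabla v,\nabla v).
\end{align*}
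In the last step we used
$v^2(|\nabla^2v|^2-(\Delta v)^2)=-n(n-1)(H_2+2wH_1+w^2)$. We also have
$\dv(v^{-n}\nabla v)=nv^{-n-1}(H_1-w)$. If $E$ is smooth as well, it follows that
\[
\dv X=n(n-1)D+v^{1-n}\Ric(\nabla v,\nabla v)+(n-1)E'v^{-n}|\nabla v|^2
\ge n(n-1)D.
\]
This computation does not use (\ref{hyp}). We may therefore approximate $v$ in
$C^2_{loc}$ by smooth functions, and $E$ locally uniformly by smooth nondecreasing
functions. Thus $\dv X\ge n(n-1)D$ holds for our $v$ and $E$ in the sense of
distributions. By (\ref{G}),
\[
|X|^2\le Cv^{4-2n}G^2\le Cv^{2-n}D\,\Delta v.
\]
Testing with $\eta^2$ and using the Cauchy--Schwarz inequality, we obtain
(\ref{cacc}).
\done

We write $B(x,r)$ for the open geodesic ball, $|B|$ for the volume of $B$, and
$(f)_B$ for the mean value of $f$ on $B$. Besides the Laplacian and Bishop--Gromov
comparison theorems, we use two standard consequences of $\Ric\ge0$. Let $B$ be a
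ball of radius $r$. The first is Buser's Poincar\'e inequality (\cite{B}; see also
\cite{SC2}): for locally Lipschitz $f$,
\begin{equation}\label{poin}
(|f-(f)_B|)_B\le Cr\,(|\nabla f|)_B.
\end{equation}
The second is the weak Harnack inequality: for $f$ positive and superharmonic on $M$,
\begin{equation}\label{wh}
(f^q)_B\le C(n,q)\,(\inf_Bf)^q,\qquad 0<q<\frac n{n-2}.
\end{equation}
It is given by Moser's iteration, as in theorem 8.18 of \cite{GT}, with the scale
invariant local Sobolev inequality of \cite{SC1}.

Define
\[
\mu(B):=\int_BD,\qquad m(x,r):=\sup_{B(x,r)}v,\qquad
e(x,r):=\frac{|B(x,r)|}{r^4\,m(x,r)^{n-3}}.
\]
Our aim is the estimate $\mu(B(x,r))\le Ce(x,r)$. We fix the exponents
\[
p:=\frac n2-\frac18,\qquad\gamma:=\frac1p\Big(n-\frac12\Big)<2.
\]

\begin{lem}\label{lem2}
There is $c_0=c_0(n)\in(0,1)$ such that the following hold for $B=B(x,r)$ and
$R\ge r$.
\begin{enumerate}
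\item[(a)] $m(x,R)\le(R/r)^2m(x,r)$.
\item[(b)] $(v^{-p})_B\le Cm(x,r)^{-p}$, and $v\ge c_0m(x,r)$ on at least half of $B$.
\item[(c)] $(\Delta v)_B\le Cr^{-2}m(x,r)$.
\item[(d)] $(G)_B\le Cr^{-3}m(x,r)\big(\mu(B)/e(x,r)\big)^{1/2}$.
\item[(e)] $e(x,3r)\le Ce(x,r)$, and $e(x,r)\le C(R/r)^{2n-2}e(y,R)$ if $d(x,y)\le2R$.
\end{enumerate}
\end{lem}
\pf{Lemma~\ref{lem2}} Let $d=d(x,\cdot)$. By the Laplacian comparison theorem,
$d^{2-n}$ is subharmonic on $M\setminus\{x\}$. The maximum principle gives
$u\ge(\inf_Bu)\,r^{n-2}(d^{2-n}-L^{2-n})$ on $\{r\le d\le L\}$. Letting
$L\to\infty$ proves (a). Part (b) is (\ref{wh}) for $u$ with $q=2p/(n-2)$, followed
by Chebyshev's inequality.

By (\ref{lap}), for Lipschitz $\eta$ with compact support,
\[
\int\eta^2\Delta v=-2\int\eta\nabla\eta\cdot\nabla v
\le2\Big(\int\eta^2\Delta v\Big)^{1/2}\Big(\int v|\nabla\eta|^2\Big)^{1/2}.
\]
Take $\eta=\min\{1,(2-d/r)^+\}$. Then (c) follows from (a) and volume comparison.
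By (\ref{G}),
\[
(G)_B^2\le Cm(x,r)^{n-2}\,\frac{\mu(B)}{|B|}\,(\Delta v)_B,
\]
so (c) implies (d). The first inequality in (e) follows from volume comparison,
because $n\ge3$. For the second, use
$m(y,R)\le m(x,3R)\le9(R/r)^2m(x,r)$ and $|B|\le|B(y,3R)|\le3^n|B(y,R)|$.
\done

The next lemma concerns points at which $\mu$ is small on all scales. If $u$ is
large at such a point, then nearby it is almost as large as a fundamental solution.

\begin{lem}\label{lem3}
There is $\epsilon_0=\epsilon_0(n)\in(0,1)$ with the following property. If
\begin{equation}\label{small}
\mu(B(x,s))\le\epsilon_0\,\frac sr\,e(x,s),\qquad\forall~0<s\le r,
\end{equation}
then
\[
m(x,s)\le C\big(v(x)+(s/r)^\gamma m(x,r)\big),\qquad\forall~0<s\le r.
\]
\end{lem}
\pf{Lemma~\ref{lem3}} Write $m_s=m(x,s)$ and $(f)_s=(f)_{B(x,s)}$. Let $t=c_0m_r$,
and consider the locally Lipschitz functions
\[
Q:=\Big(\frac wv+\int_v^t\frac{E(\xi)}{\xi^2}\,d\xi\Big)^+,\qquad
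f:=\min\{v,t\}^{1/2}.
\]
Since $\nabla(w/v)=v^{-2}A\nabla v$, the function inside the parentheses has gradient
$v^{-2}N\nabla v$. Hence $|\nabla Q|\le G$ almost everywhere. On $\{v<t\}$ we have
$Q\ge w/v$, so $|\nabla f|^2\le Q$ almost everywhere on $M$. On $\{v\ge t\}$ we have
$Q\le w/v\le\Delta v$.

By (\ref{poin}), Lemma~\ref{lem2}(d) and (\ref{small}),
\begin{equation}\label{osc}
(|Q-(Q)_s|)_s\le C\epsilon_0^{1/2}\,\frac{m_r}{r^2}\Big(\frac sr\Big)^{-3/2},
\qquad 0<s\le r.
\end{equation}
Average the inequality $(Q)_r\le Q+|Q-(Q)_r|$ over $B(x,r)\cap\{v\ge t\}$. By
Lemma~\ref{lem2}(b), (c) and by (\ref{osc}), this gives $(Q)_r\le Cm_rr^{-2}$.
Summing (\ref{osc}) over dyadic radii, we find for $s=2^{-j}r$ that
\[
(Q)_s\le C\,\frac{m_r}{r^2}\Big(1+\epsilon_0^{1/2}\Big(\frac sr\Big)^{-3/2}\Big).
\]
Another application of (\ref{poin}) yields
\[
|(f)_s-(f)_{s/2}|\le Cs\,(Q)_s^{1/2}
\le Cm_r^{1/2}\Big(\frac sr+\epsilon_0^{1/4}\Big(\frac sr\Big)^{1/4}\Big).
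\]
As $s\to0$, $(f)_s\to f(x)\le v(x)^{1/2}$. Thus, for $\theta=2^{-j}$,
\[
(f)_{\theta r}\le v(x)^{1/2}+Cm_r^{1/2}(\theta+\epsilon_0^{1/4}).
\]
On the other hand $c_0m_{\theta r}\le t$, so Lemma~\ref{lem2}(b) gives
$(f)_{\theta r}\ge\frac12(c_0m_{\theta r})^{1/2}$. Consequently
\[
m_{\theta r}\le Cv(x)+C(\theta^2+\epsilon_0^{1/2})m_r.
\]
Since $\gamma<2$, we can fix first $\theta<1$ and then $\epsilon_0$, both depending
only on $n$, so that $m_{\theta r}\le Cv(x)+\theta^\gamma m_r$. Hypothesis
(\ref{small}) remains true when $r$ is decreased. We may therefore iterate this
inequality, and the lemma follows.
\done

By a {\it cutoff for} $B(x,r)$ we mean a Lipschitz function $\eta:M\to[0,1]$ which
equals $1$ on $B(x,r)$ and $0$ outside $B(x,2r)$. Let
\[
\cp(x,r):=\inf\Big\{\int_M|\nabla\eta|^2v^{2-n}\Delta v\ \Big|\
\eta\mbox{ is a cutoff for }B(x,r)\Big\}.
\]

\begin{prop}\label{prop1}
For every $\epsilon>0$ there is $C_\epsilon$, depending only on $n$ and $\epsilon$,
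such that
\[
\cp(x,R)\le C_\epsilon\,e(x,R)+\epsilon\,\mu(B(x,2R)),\qquad\forall~x\in M,~R>0.
\]
\end{prop}

\begin{lem}\label{lem4}
Let $0<\epsilon\le\min\{\epsilon_0,\frac1{12}\}$, $x\in M$ and $R>0$. There is a
finite, possibly empty, family of disjoint balls $B(y_i,r_i)$ such that
\begin{equation}\label{balls}
r_i\le\epsilon R,\qquad B(y_i,6r_i)\subset B(x,2R),\qquad
e(y_i,r_i)\le\frac R{r_i}\,\mu(B(y_i,r_i)),
\end{equation}
and
\begin{equation}\label{rec}
\cp(x,R)\le C(n,\epsilon)\,e(x,R)+C\sum_i\Big(\frac{r_i}R\Big)^2\cp(y_i,3r_i).
\end{equation}
\end{lem}
\pf{Lemma~\ref{lem4}} Let $m=m(x,2R)$. For a number $\ell\in(0,\epsilon)$ to be
chosen, put $\tau=(\ell/\epsilon)^\gamma$ and
\[
S:=\{y\mid d(x,y)\le\tfrac32R,\ v(y)\le\tau m\},
\]
\[
Z:=\{y\in S\mid\mu(B(y,s))\le\tfrac sR\,e(y,s)\ \mbox{ for all }0<s\le\epsilon R\}.
\]

We first show that $Z$ is small. Let $z_1,\dots,z_J$ be a maximal subset of $Z$ with
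mutual distances at least $2\ell R$. The balls $B(z_j,2\ell R)$ cover $Z$. The balls
$B(z_j,\ell R)$ are disjoint, lie in $B(x,2R)$, and each has volume at least
$(\ell/4)^n|B(x,2R)|$. On them $v\le C\tau m$, by Lemma~\ref{lem3} with
$r=\epsilon R$. Lemma~\ref{lem2}(b) on $B(x,2R)$ now gives $J\ell^n\tau^{-p}\le C$.
Since $\gamma p=n-\frac12$, this reads
\[
J\ell\le C\epsilon^{\frac12-n}\ell^{\frac12}.
\]
We fix $\ell=\ell(n,\epsilon)$ so that the right side is at most $\frac1{16}$.

Remove from $[R,\frac32R]$ the intervals of length $4\ell R$ centered at the numbers
$d(x,z_j)$. The remaining set $\Lambda$ has length $|\Lambda|\ge R/4$. Define
\[
\zeta(y):=\frac{|\Lambda\cap[d(x,y),\infty)|}{|\Lambda|}.
\]
This function is $\frac4R$-Lipschitz. It equals $1$ on $B(x,R)$, vanishes outside
$B(x,\frac32R)$, and is constant on each $B(z_j,2\ell R)$.

The set $S':=S\setminus\bigcup_jB(z_j,2\ell R)$ is compact and does not meet $Z$. So
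each of its points is the center of a ball with the properties (\ref{balls}). Take a
finite subcover and apply Vitali's lemma. We obtain disjoint balls $B(y_i,r_i)$
satisfying (\ref{balls}) such that the balls $B(y_i,3r_i)$ cover $S'$.

Let $\eta_i$ be any cutoff for $B(y_i,3r_i)$, let $B_i=B(y_i,6r_i)$, and put
\[
\xi_i:=\inf_{B_i}\zeta+\big(\sup_{B_i}\zeta-\inf_{B_i}\zeta\big)\eta_i.
\]
Then $\xi_i\le\zeta$ on $\partial B_i$, $\xi_i\ge\zeta$ on $B(y_i,3r_i)$, and
$|\nabla\xi_i|\le48(r_i/R)|\nabla\eta_i|$. Define $\eta(y)$ as the largest of
$\zeta(y)$ and the numbers $\xi_i(y)$ for which $y\in B_i$. Because $\xi_i\le\zeta$ on
$\partial B_i$, the function $\eta$ is Lipschitz, and it is a cutoff for $B(x,R)$. At
every point $\eta$ equals $\zeta$ or one of the $\xi_i$. At every point of $S'$ it
equals one of the $\xi_i$. Two Lipschitz functions have the same gradient almost
everywhere on the set where they agree, and $\nabla\zeta=0$ on $S\setminus S'$.
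Hence, almost everywhere,
\[
|\nabla\eta|^2\le\frac{16}{R^2}\,{\bf 1}_{B(x,2R)\cap\{v>\tau m\}}
+C\sum_i\Big(\frac{r_i}R\Big)^2|\nabla\eta_i|^2.
\]
Multiply by $v^{2-n}\Delta v$ and integrate. By Lemma~\ref{lem2}(c), the first term
contributes at most $C\tau^{2-n}e(x,R)$. Taking the infimum over the $\eta_i$ proves
(\ref{rec}).
\done

\pf{Proposition~\ref{prop1}} Fix a ball $\Omega\subset M$, and let
\[
\Theta:=\sup\Big\{\frac{\cp(x,R)}{e(x,R)+\mu(B(x,2R))}\ \Big|\
B(x,2R)\subset\Omega\Big\}.
\]
This number is finite. Indeed, the radii involved are bounded because $M$ is
noncompact, and the cutoff $\min\{1,(2-d(x,\cdot)/R)^+\}$ shows that
\[
\cp(x,R)\le CR^2\,(\sup_\Omega v)^{n-3}\,\sup_\Omega(v^{2-n}\Delta v)\;e(x,R).
\]

Let $B(x,2R)\subset\Omega$, and take $\epsilon$ and the balls of Lemma~\ref{lem4}. Then
\[
\cp(y_i,3r_i)\le\Theta\big(e(y_i,3r_i)+\mu(B(y_i,6r_i))\big).
\]
By Lemma~\ref{lem2}(e), (\ref{balls}) and disjointness,
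\[
\sum_i\Big(\frac{r_i}R\Big)^2e(y_i,3r_i)\le C\sum_i\frac{r_i}R\,\mu(B(y_i,r_i))
\le C\epsilon\,\mu(B(x,2R)).
\]
For each $j\ge0$, consider the indices with
$2^{-j-1}\epsilon R<r_i\le2^{-j}\epsilon R$. By disjointness and volume comparison, no
point lies in more than $C$ of the corresponding balls $B(y_i,6r_i)$. Summing over
$j$, we get
\[
\sum_i\Big(\frac{r_i}R\Big)^2\mu(B(y_i,6r_i))\le C\epsilon^2\mu(B(x,2R)).
\]
Thus (\ref{rec}) gives, with $C_1=C_1(n)$,
\begin{equation}\label{theta}
\cp(x,R)\le C(n,\epsilon)\,e(x,R)+C_1\epsilon\,\Theta\,\mu(B(x,2R)).
\end{equation}
Use this first with a value $\epsilon=\epsilon_1(n)$ for which
$C_1\epsilon_1\le\frac12$. It gives $\Theta\le C(n,\epsilon_1)+\Theta/2$, so $\Theta$
is bounded by a constant which depends only on $n$. Insert this bound in
(\ref{theta}). Since $\Omega$ is arbitrary and $\epsilon$ may be arbitrarily small,
Proposition~\ref{prop1} follows.
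\done

\pf{Theorem~\ref{thm1}} By (\ref{cacc}) and Proposition~\ref{prop1}, for every
$\epsilon>0$,
\begin{equation}\label{almost}
\mu(B(y,r))\le C(n,\epsilon)\,e(y,r)+\epsilon\,\mu(B(y,2r)),
\qquad\forall~y\in M,~r>0.
\end{equation}
We remove the last term by the absorption argument of Simon (\cite{S}). Fix $x$ and
$R$, and consider the finite number
\[
\Xi:=\sup\{r^{2n-2}\mu(B(y,r))\mid d(x,y)+2r\le2R\}.
\]
Cover a ball $B(y,r)$ occurring here by at most $C$ balls $B(y_l,r/4)$ with
$y_l\in B(y,r)$. The pairs $(y_l,r/2)$ also occur in the supremum. Applying
(\ref{almost}) and Lemma~\ref{lem2}(e) to the balls $B(y_l,r/4)$, we get
\[
\Xi\le C(n,\epsilon)R^{2n-2}e(x,R)+C\epsilon\,\Xi.
\]
With $C\epsilon=\frac12$ this yields
\begin{equation}\label{energy}
\mu(B(x,R))\le Ce(x,R)\le CR^{n-4}m(x,R)^{3-n}.
\end{equation}

By Lemma~\ref{lem2}(b), $v\ge c_0v(x)$ on at least half of $B(x,R)$. On that part,
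(\ref{lap}) gives $\Delta v\ge nE(c_0v(x))/m(x,R)$. Comparing with
Lemma~\ref{lem2}(c), we find
\[
E(c_0v(x))\,R^2\le Cm(x,R)^2.
\]
The right side of (\ref{energy}) is therefore $O(1/R)$ as $R\to\infty$, and
$D\equiv0$.

By (\ref{G}), $N=0$ wherever $\nabla v\ne0$. Such points are dense, since
$\Delta v>0$. Hence $N\equiv0$, that is,
\[
\nabla^2v=\varphi I,\qquad\varphi:=\frac{E(v)+w}{v}>0.
\]
The identity $\dv\nabla^2v=\nabla\Delta v+\Ric(\nabla v)$ holds for distributions. It
gives $(n-1)\nabla\varphi=-\Ric(\nabla v)$, so $\varphi\in C^1$. Then
$E(v)=v\varphi-w$ is a $C^1$ function on $M$ with gradient $v\nabla\varphi$. Since $E$
is nondecreasing,
\[
0\le\nabla(E(v))\cdot\nabla v=-\frac v{n-1}\Ric(\nabla v,\nabla v).
\]
As $\Ric\ge0$, this forces $\Ric(\nabla v)=0$. So $\varphi$ and $E(v)$ are constant,
and $v$ is smooth. By a theorem of Tashiro (\cite{T}), a complete manifold carrying a
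function whose Hessian is a positive constant multiple of the metric is isometric to
$\R^n$. Thus $v=(1+b^2|x-\bar x|^2)/a$ for some $\bar x\in\R^n$ and $a,b>0$. Finally
$K(u)I=A^u=2b^2a^{-2}I$. This proves Theorem~\ref{thm1}.
\done

We turn to Theorem~\ref{thm2}. From now on $k\ge3$, $M$ is the manifold named in that
theorem, and $C$ depends only on $k$. The auxiliary notation of the preceding proof is
no longer in force.

Let $s$ be the distance from the zero section of $M$, and let a prime denote $d/ds$. A
compact group of isometries acts transitively on each level set of $s$. For $s>0$, let
$\kappa_1,\dots,\kappa_{n-1}$ be the principal curvatures of the level set, and put
\[
h:=\frac1{n-1}\sum_i\kappa_i,\qquad q:=\frac1{n-1}\sum_i(\kappa_i-h)^2.
\]
Let $\alpha:=4$ if $k=3$, and $\alpha:=2k/(k-1)$ if $k\ge4$. In both cases $\alpha>2$.

\begin{lem}\label{lem5}
With a suitable numbering, the functions $s\kappa_i$ for $i<k$ and $\kappa_i/s$ for
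$i\ge k$ extend to smooth, positive, even functions of $s\in\R$, and the former equal
$1$ at $s=0$. As $s\to\infty$, we have $s\kappa_i\to1$ for all $i$, and
$s^{2+2\alpha}q\to c_*$ for some $0<c_*<\infty$.
\end{lem}
\pf{Lemma~\ref{lem5}} The Bryant--Salamon metric (\cite{BS}, \cite{GPP}) is
\[
g=\frac{dr^2}{1-r^{-4}}+\frac{r^2}4(1-r^{-4})\,g_1+\frac{r^2}2\,g_2,\qquad r\ge1,
\]
where $g_1$ and $g_2$ are fixed forms of ranks $2$ and $4$ on the principal orbit. Here
$r=1+s^2+O(s^4)$ is a smooth even function of $s$, and
\begin{equation}\label{bs}
\kappa_3=\dots=\kappa_6=\frac{r'}r,\qquad
\kappa_1=\kappa_2=\frac{r'}r\Big(1+\frac2{r^4-1}\Big).
\end{equation}
Since $r'\to1$ at infinity, the assertions follow for $k=3$.

The Stenzel metric (\cite{St}), in the form given in \cite{CGLP}, is
\[
g=\dot J\,(dr^2+g_0)+J\tanh r\;g_1+J\coth r\;g_2,\qquad
J(r)^k=\int_0^r\sinh^{k-1}2\xi\,d\xi,
\]
for $r\ge0$. Here $\dot J=dJ/dr$, and $g_0,g_1,g_2$ are fixed forms of ranks $1$, $k-1$,
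$k-1$. Both $J$ and $s$ are smooth odd functions of $r$ with positive derivative. Put
$\chi=(\sinh2r)^k/(2kJ^k)$. The principal curvatures are
$(\dot J^{1/2}\sinh2r)^{-1}$ times
\[
\chi+1,\qquad\chi-1,\qquad(k-1)(\cosh2r-\chi),
\]
with multiplicities $k-1$, $k-1$, $1$. The number $\chi$ is the mean value of $\cosh2\xi$
on $[0,r]$ for the weight $\sinh^{k-1}2\xi$. So $1<\chi<\cosh2r$ for $r>0$, and
$\chi=1+\frac{2k}{k+2}r^2+O(r^4)$ near $0$. This proves the first assertion. As
$r\to\infty$ we have, since $k\ge4$,
\[
\chi=\frac{k-1}k\cosh2r+O(e^{-2r}),\qquad
s\sim\frac k{k-1}\dot J^{1/2}\sim{\rm const}\cdot e^{(k-1)r/k}.
\]
Hence $s\kappa_i\to1$, and $s^2q$ is asymptotic to a positive multiple of $e^{-4r}$,
that is, of $s^{-2\alpha}$.
\done

Since $\Ric=0$, the Riccati equation gives $h'=-h^2-q$. Let $\phi>0$ solve
$\phi'=h\phi$. Then $(\log\phi')'=-q/h$ is integrable at infinity. We normalize $\phi$ so
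that $\phi'$ decreases to $1$. Then $\phi\ge s$, and $\phi/s\to1$ as $s\to\infty$.

We look for $v=u^{-2/(n-2)}$, depending only on $s$, with $H_k(2A^u)=1$. A constant
multiple of $u$ then solves $\sigma_k=1$. The eigenvalues of $2A^u$ are
\[
\lambda_0=2vv''-v'^2,\qquad\lambda_i=2vv'\kappa_i-v'^2\quad(1\le i\le n-1).
\]
A matrix with $\sigma_k>0$ and at most one negative eigenvalue lies in $\Gamma_k$. Indeed,
$\sigma_k$ stays positive if we first raise the smallest eigenvalue to a positive value and
then raise the others.

Set
\[
z:=2vv'h-v'^2,\qquad\rho:=\frac\phi v,\qquad\omega:=\phi'-\frac{\phi v'}v,\qquad
P:=\rho^n(z^k-1).
\]
On $\R^n$, $P$ is the known first integral for radial solutions (\cite{V}). We will show
that the curvature of $M$ can make $P$ positive, and that this keeps the solution in
existence. Note that
\begin{equation}\label{rel}
\phi\rho'=\omega\rho,\qquad\rho^2z=\phi'^2-\omega^2,\qquad\rho z=v'(\phi'+\omega).
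\end{equation}
Where $z>0$, we have $0<v'<2hv$ and $|\omega|<\phi'$. There $\lambda_i=z(1+\nu_i)$, with
\begin{equation}\label{nu}
\nu_i:=\frac{2\phi(\kappa_i-h)}{\phi'+\omega},\qquad
\delta:=\frac1{n-1}\sum_i\nu_i^2=\frac{4\phi^2q}{(\phi'+\omega)^2}.
\end{equation}
Let $\Pi_j:=\sigma_j(1+\nu_1,\dots,1+\nu_{n-1})/\binom{n-1}j$. Since $\sum\nu_i=0$,
\begin{equation}\label{Pi}
\Pi_j=1-\frac{j(j-1)}{2(n-2)}\,\delta+O(\delta^{3/2})\qquad\mbox{for bounded }\delta.
\end{equation}
The equation $H_k(2A^u)=1$ becomes
\begin{equation}\label{ode}
k\lambda_0z^{k-1}\Pi_{k-1}+(n-k)z^k\Pi_k=n.
\end{equation}
Differentiating $z$ and using $h'=-h^2-q$, we get
$\phi z'=\omega(\lambda_0-z)-\frac12z(\phi'+\omega)\delta$. Where all $1+\nu_i$ are
positive, we eliminate $\lambda_0$ by (\ref{ode}) and obtain
\begin{equation}\label{P}
\frac{\phi P'}{\rho^n}=\omega\Big[n\Big(\frac1{\Pi_{k-1}}-1\Big)
+(n-k)z^k\Big(1-\frac{\Pi_k}{\Pi_{k-1}}\Big)\Big]-\frac k2z^k(\phi'+\omega)\delta.
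\end{equation}

We call a positive solution of (\ref{ode}) {\it regular} on an interval in $[1,\infty)$ if
$z>\frac12$ and all $|\nu_i|<\frac12$ there. A regular solution has $A^u\in\Gamma_k$. By
(\ref{rel}), (\ref{Pi}) and (\ref{P}), it satisfies $\rho\le C$ and
\begin{equation}\label{Pest}
|\phi P'|\le C(\rho^n+|P|)\,\delta.
\end{equation}
On bounded intervals $v$, $1/v$, $v'$ and $v''$ remain bounded. So a regular solution can be
continued until $z$ or some $|\nu_i|$ reaches the value $\frac12$.

\begin{lem}\label{lem6}
There is $\psi_0=\psi_0(s)\in C^\infty(M)$ with $H_k(\nabla^2\psi_0)=1$ and
$\nabla^2\psi_0\in\Gamma_k$ on $M$. The function $z_0:=h\psi_0'$ is positive and tends to
$1$ as $s\to\infty$.

For each $s_0>0$ and all large $R$, the equation $H_k(2A^u)=1$, $A^u\in\Gamma_k$, has a
smooth solution $v=R+\psi_R(s)/(2R)$ on $\{s\le s_0\}$. It satisfies $v(s_0)=R$, and
$\psi_R\to\psi_0-\psi_0(s_0)$ in $C^2$ as $R\to\infty$.
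\end{lem}
\pf{Lemma~\ref{lem6}} The eigenvalues of $\nabla^2\psi_0$ are $\psi_0''$ and
$\psi_0'\kappa_i$. For $W=(\psi_0')^k$ the equation is linear:
\[
W'+\frac{k\,\sigma_k(\kappa)}{\sigma_{k-1}(\kappa)}\,W
=\frac{k\binom nk}{\sigma_{k-1}(\kappa)}.
\]
By Lemma~\ref{lem5}, the coefficient of $W$ is smooth and odd, and the right side is
$s^{k-1}$ times a smooth positive even function. The solution with $W(0)=0$ is therefore
$s^k$ times a smooth positive even function, whose value at $0$ is $\binom nk$. So $\psi_0$
is a smooth even function of $s$, and hence smooth on $M$. At most one eigenvalue of
$\nabla^2\psi_0$ is negative, so $\nabla^2\psi_0\in\Gamma_k$. At infinity the equation reads
$W'+(n-k+o(1))W/s=(n+o(1))s^{k-1}$. Thus $W/s^k\to1$ and $z_0\to1$.

For $v=R+\psi/(2R)$ and $\epsilon=1/(2R^2)$ we have
\[
2A^u=(1+\epsilon\psi)\nabla^2\psi-\frac\epsilon2|\nabla\psi|^2I.
\]
Consider the Dirichlet problem on $\{s\le s_0\}$ with $\psi=0$ on the boundary. At
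$\epsilon=0$ it is solved by $\psi_0-\psi_0(s_0)$. The linearized operator there is uniformly
elliptic and has no zeroth order term, so it is invertible in H\"older spaces. The implicit
function theorem gives $\psi_R$. By local uniqueness, $\psi_R$ is invariant under the group,
so it depends only on $s$. It is smooth by elliptic regularity, and $A^u\in\Gamma_k$ because
$\Gamma_k$ is open.
\done

For these solutions we have, at each $s\in(0,s_0]$ and as $R\to\infty$,
\begin{equation}\label{lim}
R\rho\to\phi,\qquad\omega\to\phi',\qquad z\to z_0,\qquad z'\to z_0',\qquad
\nu_i\to\frac{\kappa_i}h-1.
\end{equation}

\begin{lem}\label{lem7}
If $k=3$, there is $\beta>0$ such that $\phi^7(z_0^3-1)\ge\beta$ for all $s\ge1$.
\end{lem}
\pf{Lemma~\ref{lem7}} Let $t=2/(3r^4-1)\in(0,1]$. By (\ref{bs}), the numbers
$\kappa_i/h-1$ are $2t,2t,-t,-t,-t,-t$, and
\[
t'=-2h\,t(1-t)(2+t).
\]
For these values of $\nu_i$,
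\[
\delta=2t^2,\qquad\Pi_2=1-\frac25t^2,\qquad\Pi_3=1-\frac65t^2+\frac15t^3.
\]
Pass to the limit (\ref{lim}) in (\ref{P}), and recall that $s_0$ is arbitrary. For
$y:=z_0^3-1$ we find
\[
{\cal L}y:=(5-2t^2)\frac{y'}h+(35+4t^3-12t^4)\,y=12t^4-4t^3,\qquad s>0.
\]
On the other hand,
\[
{\cal L}(t^3)=t^3(-25+30t+54t^2-8t^3-24t^4).
\]
Since $3t^2\le2t+t^4$, it follows that
\[
{\cal L}\Big(y-\frac{t^3}6\Big)=\frac{t^3}6\,(1+42t-54t^2+8t^3+24t^4)>0.
\]
For $Y:=\phi^7(y-t^3/6)$ this means
\[
Y'\ge-h\,\frac{14t^2+4t^3-12t^4}{5-2t^2}\,Y.
\]
As $s\to0$ we have $W\sim35s^3$ and $h\sim1/(3s)$, so $y\to\frac8{27}>\frac16$. Thus $Y>0$
for small $s>0$, and hence for all $s>0$. The coefficient of $Y$ above is $O(s^{-9})$ at
infinity. Therefore $Y$ has a positive lower bound on $[1,\infty)$, and so does $\phi^7y$.
\done

We now continue the solution of Lemma~\ref{lem6} beyond $s_0$ as a solution of (\ref{ode}).
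In the next lemma the constants $C$ and $C_2$ do not depend on $s_0$ or $R$.

\begin{lem}\label{lem8}
Let $s_0$ be large, and let $R$ be large depending on $s_0$.

(a) The solution is regular on $[s_0,R/4]$. On this interval $\omega>0$,
$R\le v\le R+2s^2/R$, and
\begin{equation}\label{inner}
|P(s)-P(s_0)|\le CR^{-n}\int_{s_0}^s\xi^{n-1-2\alpha}\,d\xi,
\end{equation}
\begin{equation}\label{zest}
|z(s)^k-1|\le C(s_0/s)^n|z(s_0)^k-1|+Cs^{-4}.
\end{equation}

(b) There is $C_2$ such that, if the solution is regular on $[s_0,s_1]$ for some $s_1\ge R/4$
and $P(s_1)\ge C_2s_1^{-2\alpha}$, then it exists and is regular on $[s_0,\infty)$.
\end{lem}
\pf{Lemma~\ref{lem8}} We may assume that $\phi'\le2$ and $\phi\le2s$ for $s\ge s_0$. By
(\ref{lim}) and Lemmas~\ref{lem5} and \ref{lem6}, we have $\omega(s_0)>0$, and $z(s_0)-1$ and
the $\nu_i(s_0)$ are as small as we please.

Consider an interval starting at $s_0$ and contained in $[s_0,R/4]$ on which the solution is
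regular and $z<2$. There $v\ge R$, so $\rho\le2s/R\le\frac12$. By (\ref{rel}),
$\omega^2\ge\frac12$. Thus $\omega$ stays positive, and $v'\le2\rho\le4s/R$. This gives the
bounds on $v$, and $\rho\ge s/(2R)$. By (\ref{nu}), $|\nu_i|\le Cs^{-\alpha}$. Since
$|P|\le C\rho^n$, estimate (\ref{Pest}) gives (\ref{inner}). Dividing by $\rho^n$ and using
$2\alpha>4$ and $n>4$, we get (\ref{zest}). So $z$ stays close to $1$ and the $\nu_i$ stay
small. The interval can therefore be extended up to $R/4$, which proves (a).

Now let $s\ge R/4$ lie in the interval of regularity. Since $v'<2hv$, the function $v/\phi^2$
decreases, so $\rho\ge R/(Cs)$. By (\ref{rel}),
$\phi'+\omega=\rho^2z/(\phi'-\omega)\ge\rho^2/8$. Hence
\[
\delta\le Cs^{-2\alpha}\rho^{-4}\le CR^{-4}s^{4-2\alpha}\le CR^{-2\alpha}.
\]
In particular the $|\nu_i|$ cannot reach $\frac12$. By (\ref{Pest}) and $\rho\le C$,
\[
|P'|\le Cs^{-1-2\alpha}+CR^{-4}s^{3-2\alpha}|P|.
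\]
The coefficient of $|P|$ has integral at most $1$ over $[R/4,\infty)$, because $\alpha>2$ and
$R$ is large. If $C_2$ is large enough, Gronwall's inequality shows that $P$ remains positive
for $s\ge s_1$. Then $z>1$, so $z$ cannot reach $\frac12$ either. This proves (b).
\done

\pf{Theorem~\ref{thm2}} By Lemmas~\ref{lem6} and \ref{lem8}, it is enough to verify the
hypothesis of Lemma~\ref{lem8}(b) for some $s_0$ and all large $R$.

{\bf Case 1.}\ $k=3$. Here $n=7$ and $2\alpha=8$. By (\ref{lim}), Lemma~\ref{lem7} and
(\ref{inner}),
\[
\liminf_{R\to\infty}R^7P(R/4)\ge\beta-\frac C{s_0}.
\]
Fix $s_0$ so large that the right side is positive. Then $P(R/4)\ge C_2(R/4)^{-8}$ for large
$R$, as required.

{\bf Case 2.}\ $k\ge4$. Here $n=2k>2\alpha$. Fix $s_0$ as in Lemma~\ref{lem8}, and put
$V_R(\tau)=v(R\tau)/R$. By (\ref{zest}), $z(R\tau)\to1$ locally uniformly on $(0,\frac14]$ as
$R\to\infty$. On this interval $|V_R-1|\le2\tau^2$ and, by (\ref{rel}),
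\[
\frac{dV_R}{d\tau}=\frac{\rho z}{\phi'+\sqrt{\phi'^2-\rho^2z}}.
\]
Every subsequential limit $V$ therefore solves $dV/d\tau=\tau/(V+\sqrt{V^2-\tau^2})$ with
$V(0)=1$. Thus $V=1+\tau^2/4$, and $V_R\to V$ in $C^1_{loc}((0,\frac14])$.

The coefficients $R\kappa_i(R\tau)$ of the rescaled equation (\ref{ode}) tend to $1/\tau$
locally uniformly. The function $1+\tau^2/4$ solves the limit equation on $(0,\infty)$, with
$z\equiv1$ and $\nu_i\equiv0$. By continuous dependence, for each $L\ge1$ the solution is
regular on $[s_0,LR]$ when $R$ is large, and $V_R\to1+\tau^2/4$ in $C^1_{loc}((0,L])$. Write
$x=\tau^2/4$. At $s=R\tau$ we then have, locally uniformly in $\tau$,
\[
z\to1,\qquad\rho\to\frac\tau{1+x},\qquad\omega\to\frac{1-x}{1+x},\qquad
R^{2\alpha}\delta\to c_*\tau^{-2\alpha}(1+x)^2.
\]
By (\ref{Pi}), the square bracket in (\ref{P}) equals $\big(\frac{k(k-1)}2+o(1)\big)\delta$.
Consequently
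\[
R^{2\alpha}\phi P'\to\frac{kc_*}2\,\tau^{n-2\alpha}(1+x)^{1-n}\big((k-3)-(k-1)x\big).
\]
For small $\tau$, (\ref{inner}) and $P(s_0)=O(R^{-n})$ give
$\limsup_{R\to\infty}R^{2\alpha}|P(R\tau)|\le C\tau^{n-2\alpha}$. We may therefore integrate
from $\tau=0$, and we obtain
\[
\lim_{R\to\infty}R^{2\alpha}P(LR)
=c\int_0^{L^2/4}x^{a-1}(1+x)^{1-n}\big((k-3)-(k-1)x\big)\,dx.
\]
Here $c>0$ depends only on $k$, and
\[
a:=\frac n2-\alpha=\frac{k(k-3)}{k-1}>0,\qquad n-2-a=\frac{k^2-k+2}{k-1}>0.
\]
In terms of the Beta function ${\rm B}$, the integral over $(0,\infty)$ equals
\[
{\rm B}(a,n-1-a)\Big(k-3-\frac{(k-1)a}{n-2-a}\Big)
={\rm B}(a,n-1-a)\,\frac{2(k-3)}{k^2-k+2}>0.
\]
Hence we can fix $L$ so large that $\lim_{R\to\infty}R^{2\alpha}P(LR)>C_2L^{-2\alpha}$. For
large $R$, Lemma~\ref{lem8}(b) applies with $s_1=LR$. This proves Theorem~\ref{thm2}.
\done

\end{document}
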